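\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\BC}{{\mathbb{C}}}
\newcommand{\BQ}{{\mathbb{Q}}}
\newcommand{\BR}{{\mathbb{R}}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CR}{{\mathcal R}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Gr}{\mathrm{Gr}}

\begin{document}
\title[P=W for hyper-K\"ahler integrable systems]{P=W for hyper-K\"ahler integrable systems}
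\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $P=W$ for every complete hyper-K\"ahler manifold with a Hitchin-type circle action and a projective Lagrangian fibration over a cone: the perverse filtration of the fibration is the weight filtration of a canonical affine structure on the hyper-K\"ahler rotation. No curve, group, or moduli interpretation is assumed. The proof shows that both filtrations measure the growth of the same Gaussian $L^2$ norm on cohomology.
\end{abstract}

\baselineskip=14.5pt
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

All varieties in this paper are complex.

\subsection{The P=W phenomenon}
A moduli space of Higgs bundles and the corresponding character variety are two complex structures on one hyper-K\"ahler manifold \cite{Hit}. The $P=W$ conjecture of de Cataldo--Hausel--Migliorini \cite{dCHM} matches the perverse filtration of the first with the weight filtration of the second. This raises a basic question. Is $P=W$ a feature of bundles on curves, or is it forced by hyper-K\"ahler geometry? We show that it is forced by the geometry.

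We keep only the following features of the Hitchin system. For a hyper-K\"ahler manifold $(M,g,I,J,K)$, let $\omega_I,\omega_J,\omega_K$ be the K\"ahler forms and let $\sigma=\omega_J+\sqrt{-1}\,\omega_K$.

\begin{defn}\label{def}
A \emph{conical hyper-K\"ahler integrable system} is a connected complete hyper-K\"ahler manifold $M$ of real dimension $4r>0$ with the following structure.
\begin{enumerate}
\item[(a)] $(M,I)$ is a nonsingular variety with an algebraic $\BC^*$-action, and
\[
h: (M,I)\to A
\]
is an equivariant projective surjective morphism. Here $A$ is an affine variety of dimension $r$ which is contracted by $\BC^*$ to a point $0$.
\item[(b)] The circle $S^1\subset \BC^*$ acts by isometries, and $\sigma$ has positive weight.
\item[(c)] The circle action has a proper moment map $\mu$ with respect to $\omega_I$.
\end{enumerate}
\end{defn}

Let $Z$ be the generator of the action of $\BR_{>0}$, scaled so that $\CL_Z\sigma=\sigma$. We normalize $\mu$ by $\nabla\mu=Z$ and $\min\mu=0$. The minimum exists because the downward flow converges to the fixed locus, which lies in the compact fiber $h^{-1}(0)$. Since $\sigma$ is exact, the fibers of $h$ are Lagrangian. The perverse filtration is
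\[
P_kH^m(M,\BQ)=\mathrm{Im}\left\{H^{m-r}\big(A,{}^{\mathfrak p}\tau_{\leq k}(Rh_*\BQ_M[r])\big)\to H^m(M,\BQ)\right\}.
\]

Definition \ref{def} does not include a Betti space, and we construct one from the metric. Fix $o\in M$. Let $\CR$ be the algebra of $J$-holomorphic functions $f$ of \emph{exponential type}, meaning that $\log|f|\leq C(1+\dist(o,-))$ for some constant $C$. Our main theorem is the following.

\begin{thm}\label{main}
Let $M$ be a conical hyper-K\"ahler integrable system. Then $M_B:=\mathrm{Spec}\,\CR$ is a nonsingular affine variety with underlying complex manifold $(M,J)$, and for all $k$ and $m$,
\begin{equation}\label{PW}
P_kH^m(M,\BQ)=W_{2k}H^m(M_B,\BQ)=W_{2k+1}H^m(M_B,\BQ).
\end{equation}
\end{thm}

For the $\mathrm{GL}_N$ Hitchin system in coprime degree, (\ref{PW}) was established in rank $2$ in \cite{dCHM} and in genus $2$ in \cite{dCMS}. The general case is due to Maulik--Shen \cite{MS} and Hausel--Mellit--Minets--Schiffmann \cite{HMMS}, with a third proof by Maulik--Shen--Yin \cite{MSY}. Recent preprints treat $\mathrm{SL}_N$ in composite rank \cite{OAI}, and all reductive groups on punctured curves with generic local monodromy (Su \cite{Su}). Huang--Su \cite{HS} prove the geometric $P=W$ conjecture for reductive groups. Compact analogues are due to Shen--Yin \cite{SY} and Harder--Li--Shen--Yin \cite{HLSY}.

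The proofs of (\ref{PW}) in \cite{MS,HMMS,MSY,Su} use the moduli interpretation on both sides. They rely on universal bundles or Hecke-type operators, and on cell decompositions of character varieties as in Mellit's work \cite{Mel}. These tools do not exist in the setting of Theorem \ref{main}. We replace them by a description of both filtrations which involves only the metric and the function $\mu$. For $a\in H^m(M,\BR)$ and $t>0$, put
\begin{equation}\label{Nt}
N_t(a)=\inf\left\{\int_M|\alpha|^2e^{-t\mu}\,\vol\ :\ d\alpha=0,\ [\alpha]=a\right\}.
\end{equation}

\begin{thm}\label{growth}
Let $a\in H^m(M,\BR)$ be nonzero. Let $w$ and $k$ be minimal with $a\in W_w$ and $a\in P_k$. Then, as $t\to 0$,
\[
\mathrm{(i)}\quad N_t(a)\asymp t^{\,m-r-w/2},\qquad\qquad \mathrm{(ii)}\quad N_t(a)\asymp t^{\,m-r-k}.
\]
\end{thm}

Comparing the exponents gives $w=2k$, which is (\ref{PW}). Several properties which served as inputs to earlier proofs now follow in general.

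\begin{cor}\label{cor}
For every conical hyper-K\"ahler integrable system:
\begin{enumerate}
\item[(i)] the perverse filtration is multiplicative;
\item[(ii)] $H^*(M_B,\BQ)$ is of Hodge--Tate type;
\item[(iii)] the curious hard Lefschetz theorem holds: for all $i\geq0$,
\[
[\omega_I]^i:\Gr^W_{2r-2i}H^m(M_B,\BR)\xrightarrow{\ \sim\ }\Gr^W_{2r+2i}H^{m+2i}(M_B,\BR).
\]
\end{enumerate}
\end{cor}

In Section \ref{sec5} we check that $M_B$ is the character variety for $\mathrm{GL}_N$ and $\mathrm{SL}_N$ in coprime degree, so these cases of $P=W$ are instances of Theorem \ref{main}. We do not verify Definition \ref{def} for other moduli spaces here. Singular spaces are outside our setting, so the intersection cohomology statement of \cite{Su} is not recovered.

\subsection{Idea of the proof}
The argument has four steps, carried out in Sections 1--4.

\begin{enumerate}
\item[Step 1.] \emph{A gradient estimate}: The function $\mu$ is a moment map for $I$ and a K\"ahler potential for $J$ \cite{HKLR}. A maximum principle along quaternionic lines gives the sharp bound $|\nabla\mu|^2\leq2\mu$.

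\item[Step 2.] \emph{Algebraization}: Step 1 allows us to apply Demailly's characterization of affine varieties \cite{Dem} to $(M,J)$. On the resulting variety, $\mu$ grows like $(\log\|x\|)^2$.

\item[Step 3.] \emph{Comparison of potentials}: We prove that the growth rate of (\ref{Nt}) depends only on the size of the K\"ahler potential, even when the metrics themselves are not comparable. We then compute it for a model potential on a normal crossing compactification, and find $W$. This is in the spirit of Schmid's norm estimates \cite{Sch}.

\item[Step 4.] \emph{Localization}: In the complex structure $I$, the minimizer in (\ref{Nt}) has an explicit equivariant extension. So $N_t$ is computed exactly by an equivariant integral, whose pole order is governed by $P$. The idea comes from Witten's deformations of the de Rham complex \cite{Wit}, and from the fact, familiar in supersymmetric quantum mechanics, that on a K\"ahler manifold the Lefschetz $\mathfrak{sl}_2$ relates the Morse deformation to the equivariant one.
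\end{enumerate}

\subsection{Conventions}
We put $n=2r=\dim_\BC M$. The notation $x\lesssim y$ means $x\leq Cy$ for a constant $C$, and $x\asymp y$ means $x\lesssim y\lesssim x$. On a K\"ahler manifold, $L$ and $\Lambda$ are the Lefschetz operators and $\Delta=dd^*+d^*d$. The Weil operator $\bC$ acts on $(p,q)$-forms by $\sqrt{-1}^{\,p-q}$, and $d^c=\bC^{-1}d\bC$. Thus $[\Lambda,d]=-\bC^{-1}d^*\bC$. By \emph{cutoffs} on a complete manifold we mean compactly supported functions $0\leq\chi\leq1$ with $\chi\to1$ and $\sup|d\chi|\to0$.

\section{Geometry at infinity}

The goal of this section is to show that
\[
\rho=\sqrt{1+2\mu}
\]
is plurisubharmonic for $J$, has finite Monge--Amp\`ere mass, and is comparable to the distance function. In Sections 1 and 2, $d^c$ refers to $J$.

\subsection{The gradient estimate}
The vector field $X=IZ$ is Killing, and $\iota_X\omega_I=-d\mu$. Let $S=\nabla Z$ be the Hessian of $\mu$, viewed as a symmetric endomorphism. The flow of $Z$ preserves $I$, and $\CL_Z\sigma=\sigma$. These facts read
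\begin{equation}\label{hess}
SI=IS,\qquad SJ+JS=J,\qquad SK+KS=K.
\end{equation}
In particular $dd^c\mu=\omega_J$ and $\mathrm{div}\,Z=\mathrm{tr}\,S=n$.

\begin{prop}\label{grad}
We have $|Z|^2\leq2\mu$.
\end{prop}

\begin{proof}
For $\epsilon>0$ let $b$ solve
\[
b'=2+y\sqrt{1+y},\qquad y=\epsilon b,\qquad b(0)=\epsilon .
\]
The solution blows up at a finite time $s_\epsilon$. As $\epsilon\to0$, we have $s_\epsilon\to\infty$ and $b(s)\to2s$ for each $s$. Since $b'<2(1+y)^{3/2}$,
\begin{equation}\label{barrier}
bb''=b'(b'-2)\Big(1+\frac{y}{2+2y}\Big)<2(b'-1)(b'-2).
\end{equation}
It suffices to show that $|Z|^2<b(\mu)$ on $\{\mu<s_\epsilon\}$. Suppose not. As $\mu$ is proper, $|Z|^2/b(\mu)$ attains a maximum $\lambda\geq1$ at a point of this set. We work at that point, where $|Z|^2-\lambda b(\mu)$ has a local maximum equal to $0$.

The first derivative gives $SZ=cZ$ with $2c=\lambda b'$. By (\ref{hess}), $S$ acts by $c$ on $Z,IZ$ and by $1-c$ on $JZ,KZ$. Since $X$ is Killing and $|X|=|Z|$,
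\[
\mathrm{Hess}(|Z|^2)(e,e)=2|Se|^2-2\,\mathrm{Rm}(e,X,X,e).
\]
Sum this over the four unit vectors $e$ proportional to $X,IX,JX,KX$. The curvature terms cancel. Indeed, $\mathrm{Rm}$ is invariant under $I,J,K$ in each pair of arguments, so the first Bianchi identity for $\mathrm{Rm}(X,IX,JX,KX)$ becomes
\[
\mathrm{Rm}(IX,X,X,IX)+\mathrm{Rm}(JX,X,X,JX)+\mathrm{Rm}(KX,X,X,KX)=0 .
\]
The sum of $\mathrm{Hess}(\mu)(e,e)$ over the same vectors is $2$. The second derivative test therefore gives
\[
4c^2+4(1-c)^2\leq2\lambda b'+\lambda b''|Z|^2=4c+\lambda^2bb''.
\]
This says $2(\lambda b'-1)(\lambda b'-2)\leq\lambda^2bb''$. As $\lambda\geq1$ and $b'>2$, it contradicts (\ref{barrier}).
\end{proof}

It follows that $|d\rho|<1$, and hence
\begin{equation}\label{psh}
dd^c\rho=\rho^{-1}(\omega_J-d\rho\wedge d^c\rho)>0 .
\end{equation}

\subsection{Volume and distance}

\begin{lem}\label{volume}
We have $\Vol\{\rho\leq R\}\lesssim R^n$ and $\int_M(dd^c\rho)^n<\infty$.
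\end{lem}

\begin{proof}
For large $s$, the level set $\mu^{-1}(s)$ is regular and maps equivariantly to $A\setminus0$. By the Duistermaat--Heckman theorem \cite{DH},
\[
\frac{d}{ds}\Vol\{\mu\leq s\}=\mathrm{const}\cdot\int_{\mu^{-1}(s)/S^1}(\eta_0+s\beta)^{n-1},
\]
where $\eta_0$ is a fixed class and $\beta$ comes from $H^2(BS^1,\BR)$. Thus $\beta$ is pulled back from
\[
H^*_{S^1}(A\setminus0,\BR)=H^*(\mathrm{Proj}\,\CO(A),\BR).
\]
The variety $\mathrm{Proj}\,\CO(A)$ has dimension $r-1$, so $\beta^r=0$. Hence $\Vol\{\mu\leq s\}\lesssim s^r$, which is the first claim. For the second, two applications of Stokes' theorem give
\[
\int_{\rho\leq R}(dd^c\rho)^n=R^{-n}\int_{\rho=R}d^c\mu\wedge\omega_J^{n-1}=R^{-n}\int_{\rho\leq R}\omega_J^n .\qedhere
\]
\end{proof}

\begin{prop}\label{distance}
We have $\rho\asymp1+\dist(o,-)$.
\end{prop}

\begin{proof}
One inequality follows from $|d\rho|<1$. For the other, choose $\rho_0$ above all critical values of $\rho$, and let $\Sigma=\{\rho=\rho_0\}$. The flow $(y,\tau)\mapsto e^{\tau Z}y$ identifies $\Sigma\times[0,\infty)$ with $\{\rho\geq\rho_0\}$. Since $\mathrm{div}\,Z=n$, the volume form is $e^{n\tau}d\tau\,d\nu$ for a smooth measure $\nu$ on $\Sigma$.

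By Proposition \ref{grad}, $|Z|\leq\rho$ and $Z\rho\leq\rho$. So
\[
k_\tau(y)=e^{-\tau}\rho(e^{\tau Z}y)
\]
decreases to a limit $k(y)\geq0$. The flow line from $y$ up to time $\tau$ has length at most $\int_0^\tau e^sk_s(y)\,ds\leq\rho_0e^\tau$. In particular,
\begin{equation}\label{lower}
\Vol\,B(o,D)\gtrsim D^n\quad\text{for large }D.
\end{equation}

Let $\tau_R(y)$ be the time at which the flow line reaches $\rho=R$. Then $e^{\tau_R(y)}/R$ increases to $1/k(y)$. By Lemma \ref{volume} and monotone convergence, $k^{-n}$ is $\nu$-integrable, and so $k>0$ almost everywhere. If $k(y)>0$, the flow line up to time $\tau_R(y)$ has length at most $(1+o(1))R$. Let $\Sigma_R\subset\Sigma$ be the set of $y$ for which this segment leaves $B(o,2R)$. Dominated convergence gives
\begin{equation}\label{tail}
\Vol\big(\{\rho\leq R\}\setminus B(o,2R)\big)\leq R^n\int_{\Sigma_R}k^{-n}d\nu=o(R^n).
\end{equation}

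Now suppose that $D=\dist(o,x)$ is large and $\rho(x)\leq D/8$. Then $B(x,D/8)$ lies in the set in (\ref{tail}) with $R=D/4$. Since $M$ is Ricci-flat, the Bishop--Gromov inequality and (\ref{lower}) give
\[
\Vol\,B(x,D/8)\gtrsim\Vol\,B(x,2D)\geq\Vol\,B(o,D)\gtrsim D^n .
\]
This contradicts (\ref{tail}).
\end{proof}

\section{The Betti variety}

We now construct $M_B$ and determine the growth of $\mu$ on it.

\subsection{Tools}
We use the following form of Demailly's criterion.

\begin{thm}[{\cite[Theorems 9.1 and 9.1$'$]{Dem}}]\label{demailly}
Let $U$ be a connected complex manifold of dimension $n$ with finite-dimensional real cohomology. Let $\varphi\geq1$ be a smooth strictly plurisubharmonic exhaustion such that $\int_U(dd^c\varphi)^n<\infty$ and
\[
\mathrm{Ric}(dd^ce^\varphi)\geq-\tfrac12dd^c\psi
\]
for a smooth function $\psi\leq C\varphi$. Then $U$ is the analytification of an affine variety. Its coordinate ring contains every holomorphic $f$ with $\log^+|f|\lesssim\varphi$.
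\end{thm}

The coordinate ring in \cite{Dem} consists of the holomorphic quotients of holomorphic functions of finite $\varphi$-degree. We only need the inclusion stated above.

We also use two standard inequalities on complete manifolds of nonnegative Ricci curvature \cite{LS,SC}. Write $B_D=B(o,D)$. The implied constants are independent of $D$ and of the functions.
\begin{enumerate}
\item[(A)] If $v\geq0$ is subharmonic and $p>0$, then $\sup_{B_D}v^p\lesssim\Vol(B_{2D})^{-1}\int_{B_{2D}}v^p$.
\item[(B)] There is $p>0$ such that $\Vol(B_{2D})^{-1}\int_{B_{2D}}v^p\lesssim v(o)^p$ whenever $v\geq0$ is superharmonic on $B_{4D}$.
\end{enumerate}

\subsection{Algebraization}

\begin{prop}\label{affine}
$M_B=\mathrm{Spec}\,\CR$ is an affine variety with analytification $(M,J)$. For any closed embedding $x:M_B\hookrightarrow\BC^N$, we have
\[
\rho\asymp1+\log^+\|x\| .
\]
\end{prop}

\begin{proof}
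By (\ref{psh}), the K\"ahler form $\theta=dd^ce^\rho$ satisfies $\theta\leq e^\rho\omega_J$. Since $\omega_J$ is Ricci-flat, $\mathrm{Ric}(\theta)=-\frac12dd^c\psi$ with $\psi=\log(\theta^n/\omega_J^n)\leq n\rho$. Together with Lemma \ref{volume}, this shows that Theorem \ref{demailly} applies to $\varphi=\rho$. We obtain an affine variety $U$, and $\CR\subset\CO(U)$ by Proposition \ref{distance}.

\medskip
\noindent{\bf Claim 1.} $\CR$ separates points.

The canonical bundle of $(M,J)$ is trivialized by a parallel section. Given two points, apply H\"ormander's $L^2$ estimate for $(n,0)$-forms. Take as weight a large multiple $c\rho$ plus compactly supported logarithmic poles at the two points. This gives a holomorphic $f$ separating them with $\int|f|^2e^{-c\rho}\vol<\infty$. By (A), $f$ has exponential type.

\medskip
\noindent{\bf Claim 2.} $\CR=\CO(U)$.

By Claim 1 and Noetherianity, finitely many elements of $\CR$ define an injective morphism on $U$. It is birational onto its image. So each $f\in\CO(U)$ is a quotient $f_1/f_2$ with $f_i\in\CR$. Moving the base point, we may assume $f_2(o)\neq0$. Apply (B) to $\sup_{B_{4D}}\log|f_2|-\log|f_2|$. It shows that the $L^p$-mean of $\big|\log|f_2|\big|$ over $B_{2D}$ is $O(D)$ for large $D$. The same then holds for the subharmonic function $\log^+|f|$, and (A) gives $f\in\CR$.

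\medskip
Claim 2 gives $U=M_B$ and $\log^+\|x\|\lesssim\rho$. For the reverse inequality, choose a finite morphism $\pi:M_B\to\BC^n$, and put $\ell=\log(1+|\pi|^2)\lesssim\rho$.

Let $0\leq v_1\leq v_2$ be smooth plurisubharmonic exhaustions and let $\Theta$ be a closed positive $(n-1,n-1)$-form. Then $\int dd^cv_1\wedge\Theta\leq\int dd^cv_2\wedge\Theta$. To see this, apply Stokes' theorem to a regularized maximum of $v_1+c$ and $(1+\epsilon)v_2$, and let $c\to\infty$ and $\epsilon\to0$. Using this inequality $n-1$ times, we get
\[
\int dd^c\rho\wedge(dd^c\ell)^{n-1}\lesssim\int(dd^c\rho)^n<\infty .
\]
Thus the trace $\pi_*\rho\geq0$ is a plurisubharmonic function on $\BC^n$, and $dd^c\pi_*\rho$ has finite mass for the Fubini--Study metric. By the Lelong--Jensen formula, the mean of $\pi_*\rho$ over the sphere of radius $s$ is $O(\log s)$. Since $\pi_*\rho$ is nonnegative and subharmonic, its supremum on that sphere is also $O(\log s)$. Hence $\rho\leq\pi^*\pi_*\rho\lesssim1+\ell$.
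\end{proof}

\section{Gaussian norms and the weight filtration}

In this section we prove Theorem \ref{growth}(i). The main tool is a comparison theorem for K\"ahler potentials (Theorem \ref{compare}), which does not involve the hyper-K\"ahler structure.

\subsection{Weighted harmonic forms}
Let $\Phi$ be a smooth function on a complete oriented Riemannian manifold. The adjoint of $d$ for the measure $e^{-\Phi}\vol$ is $\delta=d^*+\iota_{\nabla\Phi}$, and
\[
\Delta_\Phi:=d\delta+\delta d=\Delta+\CL_{\nabla\Phi}.
\]
Below, $L^2$ and $\|\cdot\|$ refer to this measure.

\begin{lem}\label{harmonic}
\begin{enumerate}
\item[(i)] A cohomology class with a closed $L^2$ representative has a unique representative $\alpha$ of least norm. It is smooth and $\delta\alpha=0$.
\item[(ii)] If $\beta$ is $L^2$ and $\Delta_\Phi\beta=-c\beta$ with $c\geq0$, then $d\beta=0$, $\delta\beta=0$ and $c\beta=0$.
\end{enumerate}
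\end{lem}

\begin{proof}
The class of a closed current is detected by compactly supported closed forms. So the $L^2$ representatives form a closed affine subspace, and (i) follows by orthogonal projection and elliptic regularity. For (ii), pair the equation with $\chi^2\beta$ for cutoffs $\chi$. This gives
\[
\|\chi d\beta\|^2+\|\chi\delta\beta\|^2+c\|\chi\beta\|^2\leq2\sup|d\chi|\cdot\|\beta\|\big(\|\chi d\beta\|+\|\chi\delta\beta\|\big).\qedhere
\]
\end{proof}

\subsection{The comparison theorem}
Let $U$ be a complex manifold of dimension $n$, and let $\kappa\geq1$. A \emph{$\kappa$-potential} is a smooth exhaustion $f\geq1$ such that $\omega_f=dd^cf$ is K\"ahler and
\[
df\wedge d^cf\leq\kappa f\,\omega_f,\qquad\text{that is,}\quad|df|^2\leq\kappa f .
\]
The metric $\omega_f$ is complete, because $\sqrt f$ is proper and Lipschitz. By the Cauchy--Schwarz inequality, $\kappa$-potentials form a convex set. For $a\in H^m(U,\BR)$ and $\lambda>0$, put
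\[
\CN_f(a,\lambda)=\inf_{[\alpha]=a}\int_U|\alpha|^2_{\omega_f}\,e^{-\lambda f}\,\vol_{\omega_f}\in[0,\infty].
\]

\begin{thm}\label{compare}
There is a constant $\Gamma=\Gamma(n,\kappa)$ with the following property. If $f_0,f_1$ are $\kappa$-potentials with $\kappa^{-1}f_0\leq f_1\leq\kappa f_0$, then for all $a$ and $\lambda$,
\[
\CN_{f_1}(a,\Gamma\lambda)\leq\CN_{f_0}(a,\lambda).
\]
\end{thm}

We first record two properties of minimizers.

\begin{lem}\label{primitive}
Suppose that $\CN_f(a,\lambda)<\infty$, and let $\alpha$ be the minimizer. Then $\alpha$ is primitive. If $\fm=\int f|\alpha|^2e^{-\lambda f}\vol$ is finite, then $\|d\bC\alpha\|^2\leq\kappa\lambda^2\fm$.
\end{lem}

\begin{proof}
We have $\CL_{\nabla f}\omega_f=dd^cf=\omega_f$, so $[\CL_{\nabla f},\Lambda]=-\Lambda$. Since $\Delta$ commutes with $\Lambda$, it follows that $\Delta_{\lambda f}\Lambda\alpha=-\lambda\Lambda\alpha$. Lemma \ref{harmonic}(ii) gives $\Lambda\alpha=0$.

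Put $\beta=\bC\alpha$. From $[\Lambda,d]\alpha=0$ we get $d^*\beta=0$, and so
\[
d^*d\beta=\Delta\beta=\bC\,dd^*\alpha .
\]
Pair this with $\chi^2e^{-\lambda f}\beta$ and use $\delta\alpha=0$. We obtain
\begin{multline*}
\|\chi d\beta\|^2+\int\langle\chi d\beta,(2d\chi-\lambda\chi df)\wedge\beta\rangle e^{-\lambda f}\vol\\
=2\lambda\int\chi\langle\iota_{\nabla f}\alpha,\iota_{\nabla\chi}\alpha\rangle e^{-\lambda f}\vol .
\end{multline*}
For cutoffs $\chi$ this gives $\|\chi d\beta\|^2\leq(\lambda\sqrt{\kappa\fm}+o(1))\|\chi d\beta\|+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}]
Assume first that $\omega_{f_0}$ and $\omega_{f_1}$ are uniformly equivalent. The constants $C_1,C_2$ below depend only on $n$ and $\kappa$, and not on this equivalence. Put
\[
f_s=(1-s)f_0+sf_1,\qquad\dot f=f_1-f_0,\qquad\omega_s=\omega_{f_s},\qquad c(s)=(s(1-s))^{-1/2}.
\]
Since $\omega_s\geq(1-s)\omega_0$ and $\omega_s\geq s\omega_1$, we have
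\begin{equation}\label{fdot}
|\dot f|\leq C_1f_s,\qquad|d\dot f|_{\omega_s}\leq C_1c(s)\sqrt{f_s}.
\end{equation}
Define $\lambda_s$ by $\lambda_0=\lambda$ and $\lambda_s'=(C_1+C_2)c(s)\lambda_s$, with $C_2$ to be chosen. Since $c(s)$ is integrable, $\Gamma=\lambda_1/\lambda_0$ is finite. By (\ref{fdot}),
\begin{equation}\label{gain}
\partial_s(\lambda_sf_s)\geq C_2c(s)\lambda_sf_s .
\end{equation}
Let $G(s)=\CN_{f_s}(a,\lambda_s)$.

\medskip
\noindent{\bf Claim.} If $0<s<1$ and $G(s)<\infty$, then the upper right derivative $D^+G(s)$ is at most $0$.

\begin{proof}[Proof of Claim]
Let $\alpha$ be the minimizer at $s$, and use it as a competitor at $s'>s$. We drop the subscript $s$, and put $\beta=\bC\alpha$ and $p=n-m$. If $p<0$, then $\alpha=0$ by primitivity and there is nothing to prove.

For a K\"ahler form $\omega'$ near $\omega$, the two top-degree forms
\[
|\alpha|^2_{\omega'}\vol_{\omega'}\qquad\text{and}\qquad\pm\,\alpha\wedge\beta\wedge\omega'^{\,p}/p!
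\]
differ by a quadratic expression in the non-primitive Lefschetz components of $\alpha$ for $\omega'$. This is the pointwise Hodge--Riemann relation, and the sign depends only on $m$. By Lemma \ref{primitive} these components vanish at $\omega'=\omega$. So the two forms have the same first variation at $\omega$.

We apply dominated convergence to the change of metric, and Fatou's lemma with (\ref{gain}) to the change of weight. This gives
\[
D^+G(s)\leq|\mathcal I|-C_2c(s)\lambda\fm,\qquad
\mathcal I=\int_Ue^{-\lambda f}\alpha\wedge\beta\wedge\omega^{p-1}\wedge dd^c\dot f,
\]
where $\mathcal I=0$ if $p=0$. The integral $\mathcal I$ converges absolutely, since $dd^c\dot f$ is bounded. So we may assume $\fm<\infty$. Inserting a cutoff and integrating by parts,
\[
|\mathcal I|=\lim\left|\int_U\alpha\wedge d(\chi e^{-\lambda f}\beta)\wedge\omega^{p-1}\wedge d^c\dot f\right| .
\]
By (\ref{fdot}), the function $|d\dot f||\alpha|$ has $L^2$ norm at most $C_1c(s)\sqrt\fm$. Both $d\beta$ and $\lambda\,df\wedge\beta$ have norm at most $\lambda\sqrt{\kappa\fm}$, by Lemma \ref{primitive}. The term with $d\chi$ tends to zero. Hence $|\mathcal I|\leq C_2c(s)\lambda\fm$ for a suitable $C_2=C_2(n,\kappa)$.
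\end{proof}

The function $G$ is lower semicontinuous on $[0,1]$. Indeed, minimizers of bounded norm have a subsequence converging weakly in $L^2_{\mathrm{loc}}$, and the limit is closed and represents $a$. Together with the claim, this gives $G(1)\leq G(s)$ for $0<s<1$. Uniform equivalence of the metrics and (\ref{gain}) give $\limsup_{s\to0}G(s)\leq G(0)$. Thus $G(1)\leq G(0)$.

In general, let $f^{(j)}$ be a regularized maximum of $f_1$ and $2\kappa f_0-j$. Both arguments $v$ satisfy $dv\wedge d^cv\leq2\kappa^3f_1\,dd^cv$. The regularized maximum is a convex function whose partial derivatives are nonnegative with sum $1$. Therefore $f^{(j)}$ is a $2\kappa^3$-potential, and it is comparable to $f_0$ uniformly in $j$. It equals $2\kappa f_0-j$ outside a compact set. The case already treated gives $\CN_{f^{(j)}}(a,\Gamma\lambda)\leq\CN_{f_0}(a,\lambda)$, with $\Gamma$ independent of $j$. On any compact set, $f^{(j)}=f_1$ for large $j$. Taking a weak limit of the minimizers finishes the proof.
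\end{proof}

\subsection{A model potential}\label{sec3.3}
Choose a nonsingular projective compactification $Y$ of $M_B$ whose boundary $\bigcup D_i$ has simple normal crossings and supports an ample divisor $\sum a_iD_i$ with all $a_i>0$. Such a $Y$ is obtained by resolving a projective closure by blow-ups at infinity. Choose Hermitian metrics on the bundles $\CO(D_i)$, with canonical sections $s_i$, so that
\[
\phi_i=-\log|s_i|^2\geq1,\qquad\phi=\sum a_i\phi_i,
\]
and $dd^c\phi$ extends to a K\"ahler form $\omega_Y$ on $Y$. Then $\phi\asymp\rho$ by Proposition \ref{affine}. For $R\geq1$ and a large fixed constant $c$, put
\[
f_R=1+\frac{\phi}{R}+\frac{c\,\phi^2+\sum\phi_i^2}{R^2}.
\]
The forms $dd^c\phi_i$ are smooth on $Y$, so $\sum\phi_i\,dd^c\phi_i$ is absorbed by $c\,\phi\,\omega_Y$. Hence, uniformly in $R$,
\begin{equation}\label{model}
dd^cf_R\asymp R^{-2}\Big((R+\phi)\,\omega_Y+\sum d\phi_i\wedge d^c\phi_i\Big).
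\end{equation}
Let $z_i$ be a local equation of $D_i$, so that $dz_i/z_i+\partial\phi_i$ is smooth. In the metric (\ref{model}) we have
\begin{equation}\label{sizes}
|d\phi_i|^2\lesssim R^2,\qquad|dz_i/z_i|^2\lesssim R^2,\qquad|\xi|^2\lesssim R
\end{equation}
for any fixed smooth $1$-form $\xi$ on $Y$. In particular, $f_R$ is a $\kappa$-potential with $\kappa$ independent of $R$. Moreover
\begin{equation}\label{mass}
\Vol_{f_R}\{\phi\leq jR\}\lesssim j^nR^{-n}\qquad(j\geq1).
\end{equation}
Indeed, in a chart the volume form on this set is at most a constant times $R^{-2n}$ times a product of $n$ factors. Each factor is $jR\,|dz|^2$ or $(jR+|z_i|^{-2})|dz_i|^2$, and has integral $O(jR)$.

\begin{prop}\label{modelnorm}
Let $a\in W_wH^m(M_B,\BR)\setminus W_{w-1}$. For fixed $\lambda>0$ and $R\to\infty$,
\[
\CN_{f_R}(a,\lambda)\asymp R^{\,w-n}.
\]
\end{prop}

\begin{proof}
Put $l=w-m$. By the construction of the weight filtration \cite{Del}, $a$ is represented by a smooth logarithmic form $\alpha$ with at most $l$ factors $dz_i/z_i$ in each local term. Then $|\alpha|^2\lesssim R^{2l+(m-l)}=R^w$ by (\ref{sizes}). By (\ref{mass}), the measure $e^{-\lambda f_R}\vol$ has mass $O(R^{-n})$. Taking the real part of $\alpha$ gives the upper bound.

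For the lower bound, Poincar\'e duality provides $b\in W_{2n-w}H_c^{2n-m}(M_B,\BR)$ with $\int a\cup b\neq0$. For a set $S$ of indices let $D_S=\bigcap_{i\in S}D_i$, with $D_\emptyset=Y$. Compactly supported cohomology is computed by the complex of sheaves
\[
\BR_Y\to\bigoplus_{|S|=1}\BR_{D_S}\to\bigoplus_{|S|=2}\BR_{D_S}\to\cdots,
\]
and $W_{2n-m-l}H_c^{2n-m}$ is the image of the part with $|S|\geq l$ \cite{Del}. Resolve $\BR_{D_S}$ by germs along $D_S$ of smooth forms on $Y$. Then $b$ is represented by a cocycle $(\gamma_S)_{|S|\geq l}$, where $\gamma_S$ is a form of degree $2n-m-|S|$ defined near $D_S$.

Let $\zeta$ be a smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\zeta_i=\zeta(\phi_i/R)$. For large $R$, consider
\[
\gamma^R=\sum_S\pm\prod_{i\notin S}(1-\zeta_i)\cdot\bigwedge_{i\in S}d\zeta_i\wedge\gamma_S .
\]
With the usual \v Cech signs, this formula takes the total differential to $d$. It fixes any given compactly supported form on $M_B$, placed at $S=\emptyset$, once $R$ is large. So $\gamma^R$ is closed and represents $b$ for large $R$.

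The form $\gamma^R$ is supported where all $\phi_i\leq2R$. There $f_R$ is bounded, and the volume is $O(R^{-n})$. By (\ref{sizes}) we have $|d\zeta_i|\lesssim1$, so $|\gamma^R|^2\lesssim R^{2n-m-l}=R^{2n-w}$. The Cauchy--Schwarz inequality now gives
\[
\Big(\int a\cup b\Big)^2\leq\CN_{f_R}(a,\lambda)\int|\gamma^R|^2e^{\lambda f_R}\vol\lesssim\CN_{f_R}(a,\lambda)\,R^{\,n-w}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{growth}(i)}
By Proposition \ref{grad}, $f=1+\mu/R^2$ is a $2$-potential on $(M,J)$. Since $\phi\asymp\rho$, we have $f\asymp f_R$ uniformly in $R\geq1$. Theorem \ref{compare} gives a constant $\Gamma$, independent of $R$, with
\[
\CN_{f_R}(a,\Gamma)\leq\CN_f(a,1)\leq\CN_{f_R}(a,\Gamma^{-1}).
\]
Hence $\CN_f(a,1)\asymp R^{w-n}$ by Proposition \ref{modelnorm}. The metric of $f$ is $R^{-2}g$, so
\[
\CN_f(a,1)=e^{-1}R^{2m-2n}N_t(a),\qquad t=R^{-2}.
\]
Therefore $N_t(a)\asymp R^{n+w-2m}=t^{\,m-r-w/2}$. \qed

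\section{Gaussian norms and the perverse filtration}

In this section we prove Theorem \ref{growth}(ii). We work with the K\"ahler structure $(I,\omega)$, where $\omega=\omega_I$, and with real coefficients. We take $t$ small enough that $N_t$ is finite on every class, which is possible by Section 3.

\subsection{Equivariant cohomology}
Let $T=S^1$, let $F=M^T$, and write $H_T=H_T^*(M)$. We use the Cartan differential $d+u\iota_X$. The function $\mu$ is proper, bounded below and Morse--Bott, with compact critical set $F$. By \cite{AB,Kir}, $H_T$ is a free $\BR[u]$-module and $H_T/uH_T=H^*(M)$. Moreover, the restriction $H_T\to H^*(F)[u]$ is injective, and it is an isomorphism after inverting $u$.

These maps are morphisms of mixed Hodge structures, and $F$ is projective. So $H_T^m$ and $H^m(M,I)$ are pure, and their Weil operators $\bC$ are induced by that of $F$. The perverse filtration consists of Hodge substructures \cite{dCM}. Hence $\bC$ preserves it.

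Let $\int_T:H_T\to\BR[u^{\pm1}]$ be the integral defined by the localization formula on $F$. Put $\eta=[\omega+u\mu]\in H_T^2$, and define
\[
Q_t(x,y)=\Big(\int_Txy\,e^{-\eta}\Big)\Big|_{u=t}\qquad(x,y\in H_T).
\]

\subsection{An exact formula}
Let $\CH^m$ be the space of $T$-invariant $m$-forms which are $L^2$ for $e^{-t\mu}\vol$ and are killed by $\Delta_{t\mu}=\Delta+t\CL_Z$. By Lemma \ref{harmonic}, such forms satisfy $d\alpha=\delta\alpha=0$. Minimizers are unique, hence invariant, so $\CH^m\to H^m(M)$ is surjective. The vector field $Z$ is holomorphic, so $\bC$ commutes with $\Delta_{t\mu}$ and preserves $\CH^m$.

\begin{prop}\label{exact}
For $\alpha\in\CH^m$, the form $\widetilde\alpha=e^{(u/t)\Lambda}\alpha$ is equivariantly closed. For $\beta\in\CH^{m'}$, we have $Q_t(\widetilde\alpha,\widetilde\beta)=0$ if $m\neq m'$. If $m=m'$, then
\begin{equation}\label{HR}
Q_t(\widetilde\alpha,\widetilde\beta)=\pm\int_M\langle\alpha,\bC\beta\rangle\,e^{-t\mu}\,\vol,
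\end{equation}
with a sign depending only on $m$ and $n$.
\end{prop}

\begin{proof}
Since $\delta\bC\alpha=0$, we have $d^*\bC\alpha=-t\iota_Z\bC\alpha=-t\bC\iota_X\alpha$. The K\"ahler identity then gives
\[
d\Lambda\alpha=\bC^{-1}d^*\bC\alpha=-t\iota_X\alpha .
\]
Both $[d,\Lambda]$ and $\iota_X$ commute with $\Lambda$. It follows that $(d+u\iota_X)\widetilde\alpha=0$.

Set $u=t$. Let $\chi$ be a compactly supported function on $\BR$, equal to $1$ near $0$. The form $\chi((t\mu+\omega)/s)$, defined by Taylor expansion in $\omega$, is compactly supported and closed under $d+t\iota_X$. It equals $1$ near $F$ when $s$ is large. The localization formula \cite{AB} gives
\[
Q_t(\widetilde\alpha,\widetilde\beta)=\int_M\chi\Big(\frac{t\mu+\omega}{s}\Big)\,e^{-t\mu}\,e^{-\omega}\wedge e^\Lambda\alpha\wedge e^\Lambda\beta .
\]
The integrand is bounded by a constant times $|\alpha||\beta|e^{-t\mu}$. So we may let $s\to\infty$ and drop the cutoff.

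The operators $L$ and $\Lambda$ are self-adjoint for the wedge pairing. Hence the top-degree part of $e^{-\omega}\wedge e^\Lambda\alpha\wedge e^\Lambda\beta$ is that of
\[
\alpha\wedge e^\Lambda e^{-L}e^\Lambda\beta .
\]
Here $e^\Lambda e^{-L}e^\Lambda$ is the Weyl element of the Lefschetz $\mathfrak{sl}_2$. For $\gamma$ primitive of degree $p$ and $i+j=n-p$, it sends $L^j\gamma/j!$ to $(-1)^iL^i\gamma/i!$. Weil's formula states that
\[
*\,L^j\gamma/j!=(-1)^{p(p+1)/2}L^i\bC\gamma/i! .
\]
So on $m'$-forms the Weyl element is $(-1)^{n+m'(m'-1)/2}*\bC^{-1}$. Both assertions follow.
\end{proof}

Let $\langle-,-\rangle_t$ be the inner product on $H^m(M)$ with $\langle a,a\rangle_t=N_t(a)$.

\begin{cor}\label{schur}
The operator $\bC$ is an isometry of $\langle-,-\rangle_t$. Each $a\in H^m(M)$ has a lift $\widetilde a\in H_T^m$ which is $Q_t$-orthogonal to $uH_T^{m-2}$, and these lifts satisfy
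\[
Q_t(\widetilde a,\widetilde b)=\pm\langle a,\bC b\rangle_t .
\]
\end{cor}

\begin{proof}
The class of $\widetilde\alpha$ lifts $[\alpha]$, so these classes generate $H_T$ over $\BR[u]$. By Proposition \ref{exact}, $\widetilde\alpha$ is therefore orthogonal to $uH_T^{m-2}$ for each $\alpha\in\CH^m$.

If $[\alpha]=0$, then $\widetilde\alpha$ lies in $uH_T^{m-2}$. It is then orthogonal to $\widetilde{\bC\alpha}$, and (\ref{HR}) forces $\alpha=0$. Thus $\CH^m\simeq H^m(M)$, and every element of $\CH^m$ is a minimizer. Finally, restriction to $F$ shows that the class of $\widetilde{\bC\alpha}$ is $\bC[\widetilde\alpha]$. Hence $[\bC\alpha]=\bC[\alpha]$, and the corollary follows from (\ref{HR}).
\end{proof}

\subsection{The leading term of $Q_t$}
The equivariant decomposition theorem \cite{BBD,BL} gives
\[
Rh_*\BR_M[r]\simeq\bigoplus_k\CP_k[-k],\qquad H_T^m=\bigoplus_kH_T^{m-k-r}(A,\CP_k),
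\]
with $\CP_k$ semisimple equivariant perverse sheaves. Modulo $u$, this decomposition splits the perverse filtration. The class $\eta$ raises the perverse filtration by at most $2$, and it induces isomorphisms
\begin{equation}\label{RHL}
\eta^i:\CP_{r-i}\xrightarrow{\ \sim\ }\CP_{r+i}.
\end{equation}
This can be checked after forgetting equivariance. It is then the relative hard Lefschetz theorem for the K\"ahler class $[\omega]$; see \cite[Theorem 1]{Sai}.

The Poincar\'e pairing has components $\CP_k\to\mathbb D\CP_{k'}[k+k'-2r]$, where $\mathbb D$ is Verdier duality. They vanish for $k+k'<2r$ and are isomorphisms for $k+k'=2r$. The module $H^*_{T,c}(M)$ is free and dual to $H_T$. The map $H^*_{T,c}(M)\to H_T$ becomes an isomorphism after inverting $u$, and $\int_Txy$ extends the Poincar\'e pairing.

The next lemma is the local hard Lefschetz theorem for a cone, as in \cite[Section 14]{BL}; see also \cite{Wil}.

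\begin{lem}\label{local}
The $\BR[u]$-module $H_T^*(A,\CP_k)$ has a homogeneous basis $e_\nu$, of degrees $-i_\nu\leq0$, such that the elements $u^{i_\nu}e_\nu$ form a basis of the submodule $H^*_{T,c}(A,\CP_k)$.
\end{lem}

\begin{proof}
Summands supported at $0$ contribute basis elements with $i_\nu=0$. Let $\CP$ be the sum of the other simple summands. The modules $H_T^*(A,\CP)$ and $H_{T,c}^*(A,\CP)$ are free. As $A$ is contracted to $0$, their reductions modulo $u$ are the stalk and the costalk of $\CP$ at $0$. So the first is generated in negative degrees and the second in positive degrees. In particular, the second is contained in $u$ times the first.

The quotient is
\[
H_T^*(A\setminus0,\CP)=H^{*+1}(\mathrm{Proj}\,\CO(A),\overline\CP),
\]
where $\overline\CP$ is the semisimple perverse sheaf of geometric origin obtained by descent. On it, $u$ acts as a nonzero multiple of an ample class. By the hard Lefschetz theorem \cite{BBD}, the quotient is a sum of modules $\BR[u]/u^i$, each generated in degree $-i$. Lifts of these generators form the required basis.
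\end{proof}

Put $V=H_T/(u-1)$. The decomposition above gives $V=\bigoplus_kV^{(k)}$. The space $H_T^m$ maps isomorphically onto a graded subspace $V_m\subset V$, and $uH_T^{m-2}$ corresponds to $V_{m-2}\subset V_m$. Let $B(x,y)=\int_Txy\,|_{u=1}$, and let $E$ be multiplication by $\eta$. By homogeneity,
\begin{equation}\label{homog}
Q_t(x,y)=t^{\,m-n}B(x,e^{-tE}y)\qquad(x,y\in H_T^m).
\end{equation}
Let $\overline B$ be the part of $B$ which pairs $V^{(k)}$ with $V^{(2r-k)}$. Let $\overline E$ be the part of $E$ which maps $V^{(k)}$ to $V^{(k+2)}$. It is self-adjoint for $\overline B$.

For $x\in V^{(k)}$ and $y\in V^{(k')}$, we have $B(x,E^jy)=0$ when $k+k'+2j<2r$. Therefore
\begin{equation}\label{limit}
\lim_{t\to0}\ t^{(k+k')/2-r}B(x,e^{-tE}y)=\overline Q(x,y):=\overline B(x,e^{-\overline E}y).
\end{equation}

\begin{prop}\label{nondeg}
The form $\overline Q$ is nondegenerate on every $V_m$.
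\end{prop}

\begin{proof}
Let $V_{[i]}\subset V$ be the image of $\bigoplus_kH_T^i(A,\CP_k)$. Then $V_{[i-2]}\subset V_{[i]}$. By (\ref{RHL}), $\overline E$ preserves each $V_{[i]}$ and satisfies hard Lefschetz on it, with center $k=r$.

We claim that $\overline B$ is nondegenerate on $V_{[i]}$. Let $e_\nu^*$ be the basis of $H^*_T(A,\CP_{2r-k})$ dual to the basis $u^{i_\nu}e_\nu$ of Lemma \ref{local}. Then $e_\nu^*$ has degree $-i_\nu$, the same as $e_\nu$, and $\overline B(e_\nu,e_{\nu'}^*)=\delta_{\nu\nu'}$. The pieces of $V_{[i]}$ in $V^{(k)}$ and $V^{(2r-k)}$ are spanned by the $e_\nu$ and the $e_\nu^*$ for the same set of indices $\nu$. This proves the claim.

Let $S_i$ be the $\overline B$-orthogonal complement of $V_{[i-2]}$ in $V_{[i]}$. Classes whose total degrees have different parity are orthogonal. So $V=\bigoplus_iS_i$ is an orthogonal sum of graded subspaces, each stable under $\overline E$ and satisfying hard Lefschetz. Moreover
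\[
V_m=\bigoplus_i\ \bigoplus_{j\geq0}\ S_i\cap V^{(m-r-i-2j)} .
\]
Now take the Lefschetz decomposition of each $S_i$. It expresses $V_m$ as a $\overline Q$-orthogonal sum of subspaces
\[
\Pi\oplus\overline E\,\Pi\oplus\cdots\oplus\overline E^{\,s-1}\Pi,\qquad1\leq s\leq\ell+1,
\]
where $\Pi$ is the primitive part of $S_i\cap V^{(r-\ell)}$. On such a subspace, $\overline Q$ is the tensor product of the nondegenerate form $\overline B(x,\overline E^{\,\ell}y)$ on $\Pi$ with the matrix
\[
\left(\frac{(-1)^{\ell-p-q}}{(\ell-p-q)!}\right)_{0\leq p,q<s},
\]
whose entries with $p+q>\ell$ are zero. Let $\lambda$ be the rectangular partition with $s$ rows of length $\ell-s+1$. By the Frobenius determinant formula, the determinant of this matrix is $\pm1/|\lambda|!$ times the number of standard Young tableaux of shape $\lambda$. In particular it is nonzero.
\end{proof}

\subsection{Proof of Theorem \ref{growth}(ii)}
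Write $a\in H^m(M)=V_m/V_{m-2}$ as $\sum_ka_k$ according to the splitting of the perverse filtration. Fix Euclidean norms on the summands, and put
\[
|a|_t^2=\sum_kt^{\,m-r-k}|a_k|^2 .
\]
It suffices to show that $N_t(a)\asymp|a|_t^2$.

Choose a graded basis of $V_m$ extending one of $V_{m-2}$. Multiply the basis vectors in $V^{(k)}$ by $t^{-(m-r-k)/2}$. By (\ref{homog}) and (\ref{limit}), the matrix of $Q_t$ in this basis converges to the matrix of $\overline Q$. By Proposition \ref{nondeg}, the limit is nondegenerate on both $V_m$ and $V_{m-2}$. So the Schur complement of the block $V_{m-2}$ converges to an invertible matrix. By Corollary \ref{schur}, this Schur complement is the form $\pm\langle a,\bC b\rangle_t$. Hence, uniformly for small $t$,
\begin{equation}\label{final}
\sup_{|b|_t=1}|\langle a,\bC b\rangle_t|\asymp|a|_t .
\end{equation}

The operator $\bC$ is independent of $t$ and preserves $P_\bullet$, so $|\bC^{-1}a|_t\lesssim|a|_t$. Taking $b$ proportional to $\bC^{-1}a$ in (\ref{final}) gives $N_t(a)\lesssim|a|_t^2$ for all $a$. Then (\ref{final}) and the Cauchy--Schwarz inequality give
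\[
|a|_t^2\lesssim N_t(a)\sup_{|b|_t=1}N_t(b)\lesssim N_t(a).
\]
This proves Theorem \ref{growth}. Together with Proposition \ref{affine}, it proves Theorem \ref{main} over $\BR$. Both filtrations are defined over $\BQ$, so (\ref{PW}) follows. \qed

\section{Consequences}\label{sec5}

\subsection{Proof of Corollary \ref{cor}}
The weight filtration is multiplicative \cite{Del}, which gives (i). The relative hard Lefschetz theorem (\ref{RHL}) and the identity (\ref{PW}) give (iii).

For (ii), choose $\tau\in S^1$ with $\tau^*\sigma=-\sigma$. This is an isometry which reverses $J$. So $f\mapsto\overline{\tau^*f}$ is an antilinear automorphism of $\CR$, and $\tau$ is an algebraic isomorphism from $M_B$ to its complex conjugate. Hence $\tau^*$ carries the Hodge filtration $F^\bullet$ of $H^*(M_B,\BC)$ to $\overline F^\bullet$. But $\tau$ is isotopic to the identity. Thus $F^\bullet=\overline F^\bullet$, and only Hodge types $(p,p)$ occur. \qed

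\subsection{Hitchin systems}
Let $M$ be the moduli space of stable $\mathrm{GL}_N$- or $\mathrm{SL}_N$-Higgs bundles $(\mathcal E,\theta)$, of degree coprime to $N$, on a curve of genus at least $2$. It satisfies Definition \ref{def}, with $h$ the Hitchin map and $\mu$ a multiple of $\|\theta\|_{L^2}^2$. The complex manifold $(M,J)$ underlies the twisted character variety \cite{Hit,Fuj,Sim}. We check that the algebraic structures agree.

Hitchin's equation and the Bochner formula give $\Delta|\theta|^2\leq C|\theta|^2$ on the curve. Hence $\sup|\theta|\lesssim\|\theta\|_{L^2}\lesssim\rho$. The associated projectively flat connection differs from a unitary one by $\theta+\theta^*$. So its holonomy along a fixed loop has norm at most $e^{C\rho}$, and all trace functions lie in $\CR$. Trace functions generate the coordinate ring of the character variety. The identity map from $M_B$ to the character variety is therefore a biholomorphic morphism of nonsingular varieties, hence an isomorphism. In these cases (\ref{PW}) is the conjecture of \cite{dCHM}.

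\end{document}
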